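\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\begin{document}

\begin{center}
{\Large\bf Orthogonal form and primitive idempotents\\[.2cm] for the groups $GL_n(\Fq)$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
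\end{center}

\vskip .6cm
\begin{abstract}
An analogue of Young's orthogonal form is found for all irreducible complex representations of $GL_n(\Fq)$, for all $n$ and $q$. In a basis of Gelfand--Tsetlin type, each Chevalley generator acts as a product of three explicit unitary matrices. Their entries are built from Gauss sums, which depend on the positions of the nodes, and from a Baxterized function of the contents. A complete system of matrix units of the group ring follows.
\end{abstract}

\section{Introduction}

Young's orthogonal form gives the matrices of the generators of the symmetric group in every irreducible representation. The idempotents attached to its basis can be expressed through the Jucys--Murphy elements, or as values of a rational function by the {\it fusion procedure} \cite{Ju,Mo}, and the whole theory can be recovered from the chain of symmetric groups \cite{OV}. The orthogonal form extends to Hecke algebras \cite{Ho,We}. The fusion procedure was extended to the complex reflection groups $G(m,1,n)$ by O. Ogievetsky and L. Poulain d'Andecy \cite{OP}, and recently to Hecke--Clifford superalgebras \cite{JKLMZ}. In \cite{OP} a node of a tableau has a {\it position} and a {\it content}, and the contents of two nodes interact only if their positions coincide.

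For $m=q-1$, the group $G(m,1,n)$ consists of the monomial matrices in $G_n=GL_n(\Fq)$, and one would like an equally explicit description of the representations of $G_n$ itself. These are also labelled by tuples of partitions, with the cuspidal representations as positions. Their characters were computed by J. A. Green \cite{Gr}. By the work of D. Faddeev \cite{Fa} and A. Zelevinsky \cite{Ze}, the chain
\begin{equation}\label{chain}
G_1\subset P_2\subset G_2\subset P_3\subset\dots\subset P_n\subset G_n,
\end{equation}
where $P_k$ is the affine group of $\Fq^{k-1}$, has multiplicity free branching. So every irreducible representation has a distinguished basis, up to scalars.

As far as we know, the matrices of the generators have been written down only in special cases. S. Gelfand realized the cuspidal representations by means of Bessel functions \cite{Ge}. Formulas with Gauss sums exist in ranks two and three \cite{LS,HP}. Bases of the unipotent representations are constructed in \cite{An}. Following I. Gelfand and D. Kazhdan \cite{GK}, one can describe a cuspidal representation of $G_n$ by one scalar, a gamma factor, for each generic representation of $G_{n-1}$; over finite fields these scalars are studied in \cite{Ni,YZ,SZ,Zg}. For a general representation the restriction to $G_{n-1}$ has multiplicities, and the scalar has to be replaced by a matrix.

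In this paper we compute this matrix $R(\lambda,\nu)$ for arbitrary irreducible representations $\lambda$ and $\nu$ whose ranks are equal or differ by one (Theorem \ref{theo-R}). It is a product of Gauss sums times a real orthogonal matrix, which is given in closed form by the contents and hook lengths. We deduce the orthogonal form of every irreducible representation of $G_n$ (Theorem \ref{theo-main}). The elementary matrices act by
\[
1+E_{k,k+1}\ \mapsto\ \sR_{k-1}^{-1}\,\sS_k\,\sR_{k-1},\qquad 1+E_{k+1,k}\ \mapsto\ \sR_k^{-1}\,\sS_k^{\top}\,\sR_k ,
\]
where each of $\sR_k$ and $\sS_k$ changes a single label of a basis vector and is made of entries of the matrices $R(\lambda,\nu)$. There is no restriction on $n$, on $q$ or on the representation. The coefficients of all primitive idempotents attached to (\ref{chain}) thus become explicit; we do not claim a factorization of these idempotents like the one in \cite{OP}.

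The comparison of two opposite affine subgroups goes back to \cite{GK}. We also use the derivatives of Bernstein and Zelevinsky in the form given in \cite{Ze}, the braiding of A. Joyal and R. Street \cite{JS}, and Shahidi's description of gamma factors by intertwiners, in the finite version of \cite{SZ}. The new step is the construction of two biorthogonal bases of the multiplicity space, which give a Gauss decomposition of $R(\lambda,\nu)$.

Section \ref{sec-def} fixes the notation and treats the removal of vertical strips. The matrices $R(\lambda,\nu)$ are computed in Section \ref{sec-R}. Section \ref{sec-form} contains the orthogonal form, the idempotents and an example.

\section{Tableaux and intertwiners for the group $GL_n(\Fq)$}\label{sec-def}

\subsection{Definitions}

Let $F=\Fq$ and let $\psi$ be a non-trivial additive character of $F$. The group $G_0$ is trivial, and $G_j$ is embedded in the upper left corner of $G_n$ unless stated otherwise. Let $U_n$ be the upper unitriangular group, with the character $\psi(u)=\psi(u_{12}+u_{23}+\dots)$, and let $e_1,e_2,\dots$ be the standard columns. Set $\{n\}=\prod_{i=1}^n(q^i-1)$, so that $|G_n|=|U_n|\{n\}$.

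All modules are finite dimensional and unitary. Scalar products are linear in the second argument, and $*$ denotes the adjoint. A $G_n$-module $\sigma$ has {\it degree} $n$, and we put $d(\sigma)=\dim\sigma/\{n\}$.

A {\it position} is an irreducible cuspidal module $\rho$ of some degree $a\geqslant1$, taken up to isomorphism. We set $t_\rho=q^a$ and write $\omega_\rho$ for its central character. A {\it weight} is a finite formal sum $\kappa=\sum\kappa_\rho\,\rho$ with non-negative integer coefficients. Put
\[
|\kappa|=\sum_\rho\kappa_\rho,\quad \deg\kappa=\sum_\rho\kappa_\rho\deg\rho,\quad \omega_\kappa=\prod_\rho\omega_\rho^{\kappa_\rho},\quad
t(\kappa,\kappa')=\prod_\rho t_\rho^{\kappa_\rho\kappa'_\rho},\quad [\kappa]!=\prod_\rho\prod_{i=1}^{\kappa_\rho}\frac{t_\rho^i-1}{t_\rho-1}.
\]

A {\it multipartition} $\lambda$ is a family of Young diagrams indexed by the positions, almost all empty. A node $x$ has a position $p(x)$, a hook length $h(x)$, a row number $r(x)$, and a content $c(x)$, equal to its column number minus $r(x)$. We write $t_x=t_{p(x)}$. The weight of a family of nodes is the sum of their positions, and functions of weights are applied to such families accordingly. The weight of $\lambda/\mu$ is denoted by $\lambda-\mu$.

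We write $\mu\prec\lambda$ if $\mu\subset\lambda$ and $\lambda/\mu$ is a {\it vertical strip}, that is, it has at most one node in each row of each diagram. The case $\mu=\lambda$ is allowed.

For nodes $x,y$, families $X,Y$ of nodes, and $X$ of weight $\kappa$, define
\begin{gather}
\beta(x,y)=1+\delta_{p(x),p(y)}\,\frac{t_x-1}{1-t_x^{\,c(y)-c(x)}},\qquad \beta(X,Y)=\prod_{x\in X,\ y\in Y}\beta(x,y),\label{def-beta}\\
\vartheta(X)=\prod_{x\in X}t_x^{\,c(x)}\ \prod_\rho t_\rho^{\kappa_\rho(\kappa_\rho-1)/2},\qquad d_\lambda=\prod_{x\in\lambda}\frac{t_x^{\,r(x)-1}}{t_x^{\,h(x)}-1}.\label{def-theta}
\end{gather}
The fraction in (\ref{def-beta}) is omitted when the positions differ. We have
\begin{equation}\label{theta-mult}
\vartheta(X\sqcup Y)=\vartheta(X)\,\vartheta(Y)\,t(X,Y).
\end{equation}

The irreducible $G_n$-modules $\pi_\lambda$ are labelled by the multipartitions of degree $n$. The module $\pi_\lambda$ has central character $\omega_\lambda$, and $d(\pi_\lambda)=d_\lambda$; see \cite{Gr} and \cite[Ch.~IV]{Ma}. For the multipartition of weight $\kappa$ whose diagrams are columns, we write $\St_\kappa$ and $d_\kappa$. Then
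\begin{equation}\label{d-St}
\frac{d_{\kappa}\,d_{\kappa'}}{d_{\kappa+\kappa'}}=\frac{1}{t(\kappa,\kappa')}\,\frac{[\kappa+\kappa']!}{[\kappa]!\,[\kappa']!}.
\end{equation}

\subsection{Products of modules}

Let $\sigma$ and $\tau$ have degrees $a$ and $b$. Their product $\sigma\times\tau$ is induced from $\sigma\otimes\tau$, regarded as a module of the block upper triangular group with unipotent radical $N_{a,b}$. It is the orthogonal sum of the translates of a copy of $\sigma\otimes\tau$, whose vectors we write as $[v\otimes v']$. The product is associative, and $d(\sigma\times\tau)=d(\sigma)d(\tau)$. Set
\[
w_{a,b}=\mat{0}{1_b}{1_a}{0},\qquad C_{\sigma,\tau}[v\otimes v']=\sum_{u\in N_{a,b}}u\,w_{b,a}[v'\otimes v].
\]
The homomorphisms $C_{\sigma,\tau}\colon\sigma\times\tau\to\tau\times\sigma$ form a braiding \cite{JS}: they are natural, and
\[
C_{\sigma\times\sigma',\tau}=(C_{\sigma,\tau}\times1)(1\times C_{\sigma',\tau}),\qquad C_{\sigma,\tau\times\tau'}=(1\times C_{\sigma,\tau'})(C_{\sigma,\tau}\times1).
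\]
The definition shows that $C_{\sigma,\tau}^*=C_{\tau,\sigma}$.

For $0\leqslant j\leqslant n$ consider the subgroups
\[
H_j^+=\left\{\mat{1_j}{*}{0}{u}\right\},\qquad H_j^-=\left\{\mat{u}{*}{0}{1_j}\right\},\qquad u\in U_{n-j},
\]
of $G_n$, each with the character $\psi(u)$. On a module of degree $n$, let $\epsilon_j^\pm$ be the orthogonal projector onto the vectors which transform by this character. It commutes with $G_j$, embedded in the upper left corner for the sign $+$ and in the lower right corner for the sign $-$. Note that $\epsilon_0^+=\epsilon_0^-=:\epsilon_0$. Let $P_n^+=P_n$ be the group of matrices with last row $e_n^\top$, and $P_n^-$ the group of matrices with first column $e_1$.

We use the following known facts; see \cite[\S\S9, 13]{Ze} and \cite{Fa,Ge}.
\begin{itemize}
\item[(F1)] For $n\geqslant1$, any $G_n$-module $\pi$ is the orthogonal sum of the subspaces $g\,\epsilon_j^\pm\pi$, where $0\leqslant j<n$ and $g\in P_n^\pm/G_jH_j^\pm$. There are $\{n-1\}/\{j\}$ such cosets. An irreducible $G_j$-submodule of $\epsilon_j^\pm\pi$ generates an irreducible $P_n^\pm$-module.
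\item[(F2)] The module induced from the character $\psi$ of $U_n$ is the sum of the $\St_\kappa$ of degree $n$, each taken once. For a position $\rho$, the space $\epsilon_0\rho$ is a line and $\rho$ is irreducible under $P^+_{\deg\rho}$. Moreover, $\dim\epsilon_0(\sigma\times\tau)=\dim\epsilon_0\sigma\cdot\dim\epsilon_0\tau$.
\item[(F3)] The module $\pi_\mu\times\St_\kappa$ is the sum of the $\pi_\lambda$ with $\mu\prec\lambda$ and $\lambda-\mu=\kappa$, each taken once. The same holds for $\St_\kappa\times\pi_\mu$.
\end{itemize}

Many statements below have a {\it mirror} version, obtained by exchanging the signs $\pm$ and reversing the order of the factors in all products. The mirror of a proof is obtained in the same way.

For $\sigma,\tau$ of degrees $a,b$ define
\begin{equation}\label{def-ell}
\begin{array}{ll}
\ell^-(v,v')=q^{ab/2}\,\epsilon_j^-\,w_{a,b}[v\otimes v'],\quad& v\in\epsilon_j^-\sigma,\ \ v'\in\epsilon_0\tau,\\[.3em]
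\ell^+(v,v')=q^{ab/2}\,\epsilon_j^+\,w_{a,b}[v\otimes v'],& v\in\epsilon_0\sigma,\ \ v'\in\epsilon_j^+\tau.
\end{array}
\end{equation}
The vector $w_{a,b}[v\otimes v']$ already transforms correctly under the block diagonal part of $H_j^\pm$. So $\epsilon_j^\pm$ acts on it as a twisted average over $N_{b,a}$, with $q^{ab}$ orthogonal terms. Hence $\ell^\pm$ are isometries. They coincide for $j=0$.

A {\it word} is a product $I=\rho_1\times\dots\times\rho_s$ of positions. Choose a unit vector $W_\rho\in\epsilon_0\rho$ for each position and set $W_{\sigma\times\tau}=\ell^\pm(W_\sigma,W_\tau)$. This defines a unit vector $W_I$ spanning $\epsilon_0I$. It does not depend on the bracketing, being a positive multiple of $\epsilon_0w[W_{\rho_1}\otimes\dots\otimes W_{\rho_s}]$, where $w$ reverses the blocks.

For modules $\sigma,\tau$ with such vectors define
\[
C_{\sigma,\tau}W_{\sigma\times\tau}=\Gamma(\sigma,\tau)\,W_{\tau\times\sigma},\qquad J_\sigma(g)=\langle W_\sigma,gW_\sigma\rangle .
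\]
By the braiding identities, $\Gamma$ is multiplicative in each argument. Thus it depends only on the weights. We put
\[
\gamma(\kappa,\kappa')=\Gamma(\kappa,\kappa')/|\Gamma(\kappa,\kappa')|.
\]

The numbers $\Gamma(\rho,\rho')$ are known \cite{SZ,YZ,Zg}. Let $\rho,\rho'$ have degrees $a,b$ and correspond, in Green's parametrization, to regular characters $\alpha,\alpha'$ of $\mathbb{F}_{q^a}^\times$ and $\mathbb{F}_{q^b}^\times$. Let $K$ be the compositum of these two fields, $N_a$ and $N_b$ the norms from $K$ to them, and $\operatorname{Tr}$ the trace from $K$ to $F$. Then
\begin{equation}\label{gauss}
\Gamma(\rho,\rho')=(-1)^{ab}\alpha(-1)^b\prod_{i=1}^{\gcd(a,b)}\Bigl(-\sum_{z\in K^\times}\alpha(N_az)\,\alpha'(N_bz)^{-q^i}\,\psi(\operatorname{Tr}z)\Bigr).
\end{equation}
This formula makes our results numerical, but the proofs do not use it. The first two parts of the next Lemma are cases of a formula of \cite{SZ}; we prove them to fix the normalizations.

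\begin{lemm}\label{lemm-gamma}
Let $\sigma,\pi$ be words, or their constituents containing the vector $W$, of degrees $a,b$.
\begin{itemize}
\item[{\rm (i)}] If $b=a\geqslant1$, then $\Gamma(\sigma,\pi)=\omega_\sigma(-1)\sum_{g\in G_a}\psi\bigl((g^{-1})_{a1}\bigr)J_\pi(g)J_\sigma(g^{-1})$.
\item[{\rm (ii)}] If $b=a+1$, then $\Gamma(\sigma,\pi)=\omega_\sigma(-1)\,q^a\sum_{g\in G_a}J_\pi(w_{a,1}g)J_\sigma(g^{-1})$.
\item[{\rm (iii)}] For weights $\kappa,\kappa'$ of degrees $a,b$ we have
\[
|\Gamma(\kappa,\kappa')|=q^{ab/2}\,t(\kappa,\kappa')^{-1/2},\qquad \gamma(\kappa,\kappa')\gamma(\kappa',\kappa)=1,\qquad \gamma(\kappa,\kappa)=(-1)^{|\kappa|}\omega_\kappa(-1).
\]
\end{itemize}
\end{lemm}
\emph{Proof.} By the definitions,
\[
\Gamma(\sigma,\pi)=q^{ab/2}\sum_X\Bigl\langle W_{\pi\times\sigma},\smat{1_b}{0}{X}{1_a}[W_\pi\otimes W_\sigma]\Bigr\rangle .
\]
The term of $X$ vanishes unless there is a factorization
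\[
\mat{1_b}{0}{X}{1_a}=\mat{1_a}{Y}{0}{1_b}\mat{0}{h}{g}{0}\mat{1_b}{Z}{0}{1_a},
\]
and then it contributes $\psi(Y_{a1})J_\pi(g)J_\sigma(h)$ to $\Gamma$.

If $b=a$, then $g=X$ must be invertible, $Y=X^{-1}$ and $h=-X^{-1}$. This gives (i).

If $b=a+1$, write $X=(X_1,\zeta)$ with $\zeta$ a column. Then $X_1$ must be invertible, and
\[
g=\smat{0}{1}{X_1}{\zeta}=w_{a,1}X_1\smat{1_a}{X_1^{-1}\zeta}{0}{1},\qquad Y=(-X_1^{-1}\zeta,\ X_1^{-1}),\qquad h=-X_1^{-1}.
\]
The two factors depending on $\zeta$ cancel, and (ii) follows.

The identity $C^*=C$ gives $\overline{\Gamma(\kappa,\kappa')}=\Gamma(\kappa',\kappa)$. If $\rho\neq\rho'$, then $\rho\times\rho'$ is irreducible. Since $C$ multiplies the norm of $[v\otimes v']$ by $q^{ab/2}$, we get $|\Gamma(\rho,\rho')|=q^{ab/2}$. By (F2) and the Schur relations for $P_a^+$, the sum of $|J_\rho(g)|^2$ over all $g$ with a given last row equals $|U_a|$. So (i) gives $\Gamma(\rho,\rho)=-\omega_\rho(-1)\,q^{a(a-1)/2}$. Part (iii) follows by multiplicativity.\hfill$\square$

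\vskip .2cm
For modules $\sigma,\tau$ whose constituents have weights $\kappa,\kappa'$, set $T_{\sigma,\tau}=C_{\sigma,\tau}/\Gamma(\kappa,\kappa')$. These operators also form a braiding, satisfy $T^*_{\sigma,\tau}=T_{\tau,\sigma}$, and take $W$ to $W$. Let $T_i$ exchange the factors $i$ and $i+1$ of a word.

If the two positions differ, then $T_i^2=1$. If both are $\rho$, of degree $a$, then the endomorphisms of $\rho\times\rho$ are spanned by $1$ and $C$, and $C^2-q^{a^2}$ is a multiple of $C$. One eigenvalue of $C$ is $\Gamma(\rho,\rho)$, so $(T_i-1)(T_i+t_\rho)=0$.

By \cite{HL}, the $T_i$ generate all homomorphisms between words. The endomorphism algebra of a word of weight $\kappa$ is the tensor product of the Hecke algebras of the groups $S_{\kappa_\rho}$ with parameters $t_\rho$. We apply the orthogonal form of these algebras \cite{Ho,We}.

A standard tableau $S$ of shape $\lambda$ is an ordering $x_1,\dots,x_s$ of its nodes which increases along rows and columns. Its word is $p(x_1)\times\dots\times p(x_s)$. There are isometric embeddings $v_S$ of $\pi_\lambda$ in the word of $S$, which decompose every word into an orthogonal sum, such that
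\begin{equation}\label{hoef}
T_i\,v_S=\bigl(1-\beta(y,x)\bigr)v_S+\sqrt{\beta(x,y)\beta(y,x)}\ v_{s_iS},\qquad x=x_i,\ \ y=x_{i+1}.
\end{equation}
Here $s_iS$ is obtained by exchanging $x$ and $y$, and the last term vanishes if $s_iS$ is not standard. If $x_i$ is the $k$-th node of its position, the Jucys--Murphy element $T_{i-1}\dots T_1T_1\dots T_{i-1}$ acts on $v_S$ by $t_{x_i}^{k-1+c(x_i)}$. So the full twist, which is the product of these elements, acts on $v_S$ by $\vartheta(\lambda)$.

\subsection{Vertical strips}

For a weight $\kappa$, each word $I$ of weight $\kappa$ carries exactly one embedding $v_S$ of $\St_\kappa$; call it $v_I$. The $T_i$ permute these embeddings. So there is a unit vector $W\in\St_\kappa$ with $v_IW=W_I$ for all $I$. Let
\[
\Delta\colon\St_{\kappa+\kappa'}\to\St_\kappa\times\St_{\kappa'}
\]
be the isometric homomorphism taking $W$ to $W$. Then $(v_I\times v_{I'})\Delta=v_{I\times I'}$ and $T\Delta=\Delta$.

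Suppose that the first nodes of $S$ form a tableau $S_0$ of shape $\mu$. By (\ref{hoef}), the operators $T_i$ on the first factors act on $v_S$ as they act on $v_{S_0}$. Hence $v_S=(v_{S_0}\times1)\,v_{S/S_0}$, where the isometry $v_{S/S_0}$ depends only on the skew tableau.

Let $\mu\prec\lambda$ and $\kappa=\lambda-\mu$. For a standard skew tableau $Q=(x_1,\dots,x_k)$ of shape $\lambda/\mu$ set
\[
\alpha_Q=\Bigl(\frac1{[\kappa]!}\prod_{i<j}\beta(x_i,x_j)\Bigr)^{1/2}.
\]
In a vertical strip, $\beta(x,y)$ is positive unless $y$ is directly above $x$, in which case it is zero. So $\alpha_Q>0$, and the same product vanishes for a non-standard ordering. The symmetrization identity \cite[III (1.4)]{Ma}, applied to each position, gives $\sum\alpha_Q^2=1$, the sum being over the $Q$ with a given word $I$.

By (\ref{hoef}), each $T_i$ takes the sum $\sum\alpha_Qv_Q$ for a word $I$ to the same sum for the permuted word. Therefore there is a homomorphism $\phi^+_{\lambda\mu}\colon\pi_\mu\times\St_\kappa\to\pi_\lambda$, whose adjoint is an isometry, such that for every $I$
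\begin{equation}\label{def-phi}
(1\times v_I)\,\phi^{+*}_{\lambda\mu}=\sum_Q\alpha_Q\,v_Q .
\end{equation}
The full twist on a product is $T^2$ times the full twists of the factors, and it is trivial on $\St_\kappa$. So $\phi^+_{\lambda\mu}T^2=(\vartheta(\lambda)/\vartheta(\mu))\,\phi^+_{\lambda\mu}$. Hence there is $\phi^-_{\lambda\mu}\colon\St_\kappa\times\pi_\mu\to\pi_\lambda$, again with isometric adjoint, such that
\begin{equation}\label{phi-T}
\phi^\pm_{\lambda\mu}\,T=\sqrt{\vartheta(\lambda)/\vartheta(\mu)}\ \phi^\mp_{\lambda\mu}.
\end{equation}

\begin{lemm}\label{lemm-6j}
Let $\mu\prec\lambda$ and $\mu\subset\eta\subset\lambda$. Put
\[
A=\Bigl(\frac{[\eta-\mu]!\,[\lambda-\eta]!}{[\lambda-\mu]!}\ \beta(\eta/\mu,\lambda/\eta)\Bigr)^{1/2}.
\]
The following identities and their mirror versions hold:
\begin{itemize}
\item[{\rm (i)}] $\phi^+_{\lambda\eta}\,(\phi^+_{\eta\mu}\times1)(1\times\Delta)=A\,\phi^+_{\lambda\mu}$,
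\item[{\rm (ii)}] $\phi^+_{\lambda\eta}\,(\phi^-_{\eta\mu}\times1)(1\times T)(\Delta\times1)=A\sqrt{\vartheta(\lambda)/\vartheta(\eta)}\ \phi^-_{\lambda\mu}$.
\end{itemize}
\end{lemm}
\emph{Proof.} By (F3), the left hand side of (i) is a multiple of $\phi^+_{\lambda\mu}$. If a tableau $Q$ of shape $\lambda/\mu$ consists of $Q_1$ of shape $\eta/\mu$ followed by $Q_2$, then $\alpha_Q=A\,\alpha_{Q_1}\alpha_{Q_2}$. So (\ref{def-phi}) shows that the multiple is $A$.

For (ii), replace $\phi^-_{\eta\mu}$ by $\sqrt{\vartheta(\mu)/\vartheta(\eta)}\,\phi^+_{\eta\mu}T$. The braiding identities give
\[
(T\times1)(1\times T)(\Delta\times1)=(1\times\Delta)\,T,
\]
and it remains to apply (i) and (\ref{phi-T}).

The mirror of (i) reads $\phi^-_{\lambda\eta}(1\times\phi^-_{\eta\mu})(\Delta\times1)=A\,\phi^-_{\lambda\mu}$. To prove it, replace $\phi^-_{\lambda\eta}$ by $\sqrt{\vartheta(\eta)/\vartheta(\lambda)}\,\phi^+_{\lambda\eta}T$. Then use $T(1\times\phi^-_{\eta\mu})=(\phi^-_{\eta\mu}\times1)(1\times T)(T\times1)$, the relation $T\Delta=\Delta$, and (ii). The mirror of (ii) follows from the mirror of (i) as (ii) followed from (i).\hfill$\square$

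\vskip .2cm
For $\mu\prec\lambda$ of degree $j$ set $n_{\lambda\mu}=(d_\lambda/d_\mu d_{\lambda-\mu})^{1/2}$ and define $\iota^\pm_{\lambda\mu}\colon\pi_\mu\to\epsilon^\pm_j\pi_\lambda$ by
\begin{equation}\label{def-iota}
\iota^+_{\lambda\mu}v=\frac{\gamma(\mu,\lambda)}{n_{\lambda\mu}}\ \phi^+_{\lambda\mu}[v\otimes W],\qquad
\iota^-_{\lambda\mu}v=\frac{\gamma(\lambda,\mu)}{n_{\lambda\mu}}\ \phi^-_{\lambda\mu}[W\otimes v].
\end{equation}
These $G_j$-maps are isometries. Indeed, the compression of the projector $\phi^{+*}\phi^+$ to $[\pi_\mu\otimes\St_{\lambda-\mu}]$ is a scalar by Schur's lemma, and taking traces shows that this scalar is $n_{\lambda\mu}^2$. Frobenius reciprocity, (F2) and (F3) give
\begin{equation}\label{deriv}
\epsilon_j^\pm\pi_\lambda=\bigoplus_{\mu\prec\lambda,\ \deg\mu=j}\iota^\pm_{\lambda\mu}\pi_\mu .
\end{equation}

\begin{lemm}\label{lemm-K}
Let $\mu\prec\lambda$ and $\mu\subset\eta\subset\lambda$. For $v\in\pi_\mu$ we have
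\[
\phi^+_{\lambda\eta}\,\ell^-(\iota^-_{\eta\mu}v,W)=K^\lambda_{\mu\eta}\,\iota^-_{\lambda\mu}v,\qquad
\phi^-_{\lambda\eta}\,\ell^+(W,\iota^+_{\eta\mu}v)=K^\lambda_{\mu\eta}\,\iota^+_{\lambda\mu}v,
\]
where $K^\lambda_{\mu\eta}=n_{\lambda\eta}\bigl(\vartheta(\lambda/\eta)\,\beta(\eta/\mu,\lambda/\eta)\bigr)^{1/2}$.
\end{lemm}
\emph{Proof.} The two identities are mirror images, so we prove the first. Let $i,j,k$ be the degrees of $\eta-\mu$, $\mu$ and $\lambda-\eta$. In $\St_{\eta-\mu}\times\pi_\mu\times\St_{\lambda-\eta}$ we have
\[
\ell^-([W\otimes v],W)=q^{-jk/2}\,(1\times C)\,[\Delta W\otimes v].
\]
Indeed, both sides equal $q^{-(i+j)k/2}\sum_u\overline{\chi(u)}\,u\,w_{i+j,k}[W\otimes v\otimes W]$, where $u$ runs over $N_{k,i+j}$ and $\chi$ is the character of $H_j^-$. By Lemma \ref{lemm-gamma},
\[
q^{-jk/2}\,C=\gamma(\lambda-\eta,\mu)\,t(\lambda-\eta,\mu)^{-1/2}\,T .
\]
Now apply $\phi^+_{\lambda\eta}(\phi^-_{\eta\mu}\times1)$ and Lemma \ref{lemm-6j}, (ii). The phases cancel, since $\gamma(\eta,\mu)\gamma(\lambda-\eta,\mu)=\gamma(\lambda,\mu)$. We obtain the required identity with a positive constant whose square is
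\[
\frac{A^2}{t(\lambda-\eta,\mu)}\ \frac{\vartheta(\lambda)}{\vartheta(\eta)}\ \frac{n^2_{\lambda\mu}}{n^2_{\eta\mu}},\qquad\text{where}\qquad
\frac{n^2_{\lambda\mu}}{n^2_{\eta\mu}}=n^2_{\lambda\eta}\,\frac{d_{\eta-\mu}\,d_{\lambda-\eta}}{d_{\lambda-\mu}}.
\]
By (\ref{theta-mult}) and (\ref{d-St}), this is $(K^\lambda_{\mu\eta})^2$.\hfill$\square$

\section{Formula for the transition matrices}\label{sec-R}

Let $\sigma$ and $\pi$ be modules of degrees $m$ and $n$, with $n=m+1$ or $n=m$. We define a Hilbert space $\cM(\sigma,\pi)$, and for each of its elements $f$ two systems of {\it coordinates}
\[
f_j^\pm\in\Hom_{G_j}(\epsilon_j^\pm\sigma,\epsilon_j^\pm\pi),\qquad 0\leqslant j\leqslant m.
\]
We call $j$ the {\it level}.

\vskip .2cm\noindent
{\it Case A: $n=m+1$.} Let $\cM(\sigma,\pi)=\Hom_{G_m}(\sigma,\pi)$, with $\|f\|^2=\tr(f^*f)/\{m\}$, and put
\[
f_j^+=\epsilon_j^+f,\qquad f_j^-=\epsilon_j^-\,w_{m,1}f .
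\]
{\it Case B: $n=m$.} Let $\cM(\sigma,\pi)$ consist of the functions $f\colon F^m\to\Hom_{\mathbb C}(\sigma,\pi)$ such that $f(g\zeta)=gf(\zeta)g^{-1}$, with $\|f\|^2=\sum_\zeta\tr\bigl(f(\zeta)^*f(\zeta)\bigr)/\{m\}$. For a row $\xi$ let
\[
\hat f(\xi)=q^{-m/2}\sum_\zeta\psi(-\xi\zeta)f(\zeta).
\]
Put
\[
f_j^+=\epsilon_j^+\hat f(e_m^\top),\quad f_j^-=\epsilon_j^-f(e_1)\quad(j<m),\qquad f_m^+=\hat f(0),\quad f_m^-=f(0).
\]
In both cases $f_j^\pm=f_j^\pm\epsilon_j^\pm$, and the coordinates are compatible with composing $f$ with homomorphisms of modules on either side.

\begin{lemm}\label{lemm-coord}
For each sign, $f\mapsto(f_j^\pm)_j$ is a bijection onto $\bigoplus_j\Hom_{G_j}(\epsilon_j^\pm\sigma,\epsilon_j^\pm\pi)$, and
\[
\|f\|^2=\sum_{j=0}^m\tr(f_j^{\pm*}f_j^\pm)/\{j\}.
\]
\end{lemm}
\emph{Proof.} In Case A, the cosets in (F1) have representatives in $G_m$. So the restriction of $\pi$ to $G_m$ is the sum of the modules induced from the $\epsilon_j^+\pi$, and Frobenius reciprocity gives the bijection. The norm formula follows by computing $\tr(ff^*)$ on the summands in (F1). For the sign $-$, do the same with $w_{m,1}f$ and the lower right $G_m$.

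In Case B, $f$ amounts to a $G_m$-map $f(0)$ and a $P_m^-$-map $f(e_1)$, and the orbit of $e_1$ has $q^m-1$ points. Apply (F1) to $f(e_1)$. For the sign $+$, do the same with $\hat f$ and use the Plancherel formula.\hfill$\square$

\vskip .2cm
Let $\lambda,\nu$ be multipartitions with $\deg\lambda-\deg\nu\in\{0,1\}$. Let $\cI(\lambda,\nu)$ be the set of $\mu$ such that $\mu\prec\lambda$ and $\mu\prec\nu$. By (\ref{deriv}), the coordinates of $f\in\cM(\pi_\nu,\pi_\lambda)$ have the form
\[
f_j^\pm=\sum_{\mu\in\cI(\lambda,\nu),\ \deg\mu=j}f^\pm[\mu]\ \iota^\pm_{\lambda\mu}\iota^{\pm*}_{\nu\mu},\qquad f^\pm[\mu]\in\mathbb{C},
\]
and $\|f\|^2=\sum_\mu d_\mu|f^\pm[\mu]|^2$. So there is a unitary matrix $R(\lambda,\nu)$, indexed by $\cI(\lambda,\nu)$, such that
\begin{equation}\label{def-R}
\sqrt{d_{\mu'}}\ f^-[\mu']=\sum_\mu R(\lambda,\nu)_{\mu'\mu}\,\sqrt{d_\mu}\ f^+[\mu].
\end{equation}
For $\eta\subset\lambda\cap\nu$, let $X_\eta$ be the disjoint union of $\lambda/\eta$ and $\nu/\eta$.

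\begin{theo}\label{theo-R}
For all $\mu,\mu'\in\cI(\lambda,\nu)$ we have
\begin{multline}\label{eq-R}
R(\lambda,\nu)_{\mu'\mu}=\omega_\nu(-1)\,\gamma(\nu,\lambda)\sum_{\mu\cup\mu'\subset\eta\subset\lambda\cap\nu}(-1)^{|\eta|}\,\frac{\sqrt{d_\mu d_{\mu'}}}{d_\eta}\\
\times\Bigl(q^{-\deg\eta}\ \vartheta(X_\eta)\ \beta(\eta/\mu,X_\eta)\ \beta(\eta/\mu',X_\eta)\Bigr)^{1/2}.
\end{multline}
All the square roots are positive. In particular, $R(\lambda,\nu)$ is symmetric.
\end{theo}
\emph{Proof.} Suppose first that $\sigma$ and $\pi$ are of the form $\St_\kappa$. Let $o_\pm\in\cM(\sigma,\pi)$ be the element whose only non-zero coordinate of sign $\pm$ has level $0$ and takes $W_\sigma$ to $W_\pi$. It has norm $1$.

\begin{prop}\label{prop-corner}
We have $\langle o_-,o_+\rangle=\omega_\sigma(-1)\,q^{-mn/2}\,\Gamma(\sigma,\pi)$.
\end{prop}
\emph{Proof.} The case $m=0$ is trivial. The left hand side equals $\langle W_\pi,(o_+)^-_0W_\sigma\rangle$. Let $\Pi$ be the map $v\mapsto\langle W_\sigma,v\rangle W_\pi$.

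In Case A, (F1) shows that $o_+=\sum_{g\in G_m/U_m}g\Pi g^{-1}$. So the left hand side is
\[
|U_m|^{-1}\sum_{g\in G_m}J_\pi(w_{m,1}g)J_\sigma(g^{-1}).
\]
In Case B we have $\hat o_+(0)=0$ and $\hat o_+(e_m^\top)=\sum_{g\in P^+_m/U_m}g\Pi g^{-1}$. By Fourier inversion, the left hand side is
\[
q^{-m/2}\,|U_m|^{-1}\sum_{g\in G_m}\psi\bigl((g^{-1})_{m1}\bigr)J_\pi(g)J_\sigma(g^{-1}).
\]
In both cases the assertion follows from Lemma \ref{lemm-gamma}.\hfill$\square$

\vskip .2cm
Now let $\sigma,\pi$ be arbitrary, $f\in\cM(\sigma,\pi)$, and let $\tau$ be a module of degree $r$. We define $\tau\times f\in\cM(\tau\times\sigma,\tau\times\pi)$ and its mirror $f\times\tau\in\cM(\sigma\times\tau,\pi\times\tau)$. In Case A set
\[
(\tau\times f)[v\otimes v']=[v\otimes fv'],\qquad w_{m+r,1}(f\times\tau)[v'\otimes v]=[w_{m,1}fv'\otimes v].
\]
In Case B set
\[
(\tau\times f)(\zeta)[v\otimes v']=q^{-r/2}[v\otimes f(\bar\zeta)v'],\qquad
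\widehat{f\times\tau}(\xi)[v'\otimes v]=q^{-r/2}[\hat f(\bar\xi)v'\otimes v],
\]
where $\bar\zeta$ consists of the last $m$ entries of $\zeta$, and $\bar\xi$ of the first $m$ entries of $\xi$. These formulas are extended by equivariance. The operations are associative and natural, and counting cosets gives
\begin{equation}\label{norm-prod}
\|\tau\times f\|^2=\|f\times\tau\|^2=d(\tau)\|f\|^2 .
\end{equation}

\begin{prop}\label{prop-prod}
Let $\sigma,\pi$ be of the form $\St_\kappa$. The following statements and their mirror versions hold.
\begin{itemize}
\item[{\rm (i)}] The only non-zero coordinate of sign $+$ of $\tau\times o_+$ has level $r$. It equals $i_\pi i_\sigma^*$, where $i_\sigma v=[v\otimes W_\sigma]$ for $v\in\tau$.
\item[{\rm (ii)}] We have $(\tau\times o_-)^-_j=0$ for $j>r$, and $(\tau\times o_-)^-_j=q^{-r/2}\,\ell_\pi\ell_\sigma^*$ for $j\leqslant r$, where $\ell_\sigma v=\ell^-(v,W_\sigma)$ for $v\in\epsilon_j^-\tau$.
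\end{itemize}
\end{prop}
\emph{Proof.} We use the following remark. Let a linear map $B$ satisfy $Bi=z\,i'$, where $i,i'$ are isometries defined on a space $E$. Then $\tr(B^*B)\geqslant|z|^2\dim E$, with equality only if $B=z\,i'i^*$.

(i) In Case B, the operator $\widehat{\tau\times o_+}(\xi)$ takes $[v\otimes v']$ to $[v\otimes\hat o_+(\xi')v']$ when $\xi=(0,\xi')$. So in both cases $(\tau\times o_+)^+_r\,i_\sigma=i_\pi$. Level $r$ therefore contributes at least $d(\tau)$ to the sum in Lemma \ref{lemm-coord}. By (\ref{norm-prod}), this is the whole sum, and (i) follows.

(ii) We claim that $(\tau\times o_-)^-_j\,\ell_\sigma=q^{-r/2}\ell_\pi$ for $j\leqslant r$.

In Case A, the permutation identity $w_{r+m,1}\,w_{r,m}=w_{r,m+1}\smat{1_r}{0}{0}{w_{m,1}}$ gives
\[
w_{r+m,1}\,(\tau\times o_-)\,w_{r,m}[v\otimes W_\sigma]=w_{r,m+1}[v\otimes w_{m,1}o_-W_\sigma].
\]
Apply $\epsilon_j^-$. On the right it absorbs the projector $\epsilon_0$ of the second factor, and $\epsilon_0w_{m,1}o_-W_\sigma=W_\pi$. The constants in (\ref{def-ell}) have the ratio $q^{rm/2}/q^{r(m+1)/2}=q^{-r/2}$, which proves the claim.

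In Case B the claim is immediate if $m=0$. If $m>0$, then $w_{r,m}^{-1}e_1=e_{r+1}$, so
\[
(\tau\times o_-)(e_1)\,w_{r,m}[v\otimes W_\sigma]=q^{-r/2}\,w_{r,m}[v\otimes W_\pi].
\]
Applying $\epsilon_j^-$ gives the claim.

By (F1), $\sum_{j<r}\dim(\epsilon_j^-\tau)/\{j\}=(q^r-1)d(\tau)$. Hence the levels $j\leqslant r$ contribute at least
\[
q^{-r}\sum_{j\leqslant r}\dim(\epsilon_j^-\tau)/\{j\}=d(\tau)
\]
to the squared norm. Again this is the whole of it, and (ii) follows.\hfill$\square$

\vskip .2cm
For $\eta\in\cI(\lambda,\nu)$, take $o_\pm\in\cM(\St_{\nu-\eta},\St_{\lambda-\eta})$ and define three elements of $\cM(\pi_\nu,\pi_\lambda)$:
\[
a_\eta=\phi^+_{\lambda\eta}(\pi_\eta\times o_+)\phi^{+*}_{\nu\eta},\qquad
b_\eta=\phi^+_{\lambda\eta}(\pi_\eta\times o_-)\phi^{+*}_{\nu\eta},\qquad
\tilde b_\eta=\phi^-_{\lambda\eta}(o_+\times\pi_\eta)\phi^{-*}_{\nu\eta}.
\]
Note that $\tilde b_\eta$ is the mirror of $b_\eta$. Set $Z_{\mu\eta}=q^{-\deg\eta/2}K^\lambda_{\mu\eta}K^\nu_{\mu\eta}$ if $\mu\subset\eta$, and $Z_{\mu\eta}=0$ otherwise.

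\begin{prop}\label{prop-b}
For $\mu,\eta\in\cI(\lambda,\nu)$ we have:
\begin{itemize}
\item[{\rm (i)}] $b_\eta^-[\mu]=\tilde b^+_\eta[\mu]=Z_{\mu\eta}$;
\item[{\rm (ii)}] $b^+_\eta[\mu]=\tilde b^-_\eta[\mu]=0$, unless $\mu=\eta$ or $\deg\mu>\deg\eta$;
\item[{\rm (iii)}] $\displaystyle\frac1{b^+_\eta[\eta]}=(-1)^{|\eta|}\,\omega_\nu(-1)\,\gamma(\nu,\lambda)\ \frac{t(\lambda-\eta,\nu-\eta)^{1/2}}{n_{\lambda\eta}\,n_{\nu\eta}}$.
\end{itemize}
\end{prop}
\emph{Proof.} For (i), apply Proposition \ref{prop-prod}, (ii), with $\tau=\pi_\eta$. Decompose $\epsilon_j^-\pi_\eta$ by (\ref{deriv}) and use Lemma \ref{lemm-K} for $\lambda$ and for $\nu$. This gives $b_\eta^-[\mu]$, and the mirror argument gives $\tilde b_\eta^+[\mu]$.

By Proposition \ref{prop-prod}, (i), and (\ref{def-iota}),
\begin{equation}\label{coord-a}
a^+_\eta[\mu]=\delta_{\mu,\eta}\ n_{\lambda\eta}\,n_{\nu\eta}\ \gamma(\lambda,\eta)\,\gamma(\eta,\nu).
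\end{equation}
So the elements $a_\eta$ form a basis, for every pair of irreducible modules. Apply this to the pair $(\St_{\nu-\eta},\St_{\lambda-\eta})$. The difference $o_--\langle o_+,o_-\rangle\,o_+$ has zero coordinate at level $0$ for the sign $+$. It is therefore a combination of elements $\phi\,(\tau\times o_+)\,\phi^*$ with $\deg\tau>0$.

Multiply on the left by $\pi_\eta$. By associativity and Proposition \ref{prop-prod}, (i), the coordinates of sign $+$ of $b_\eta-\langle o_+,o_-\rangle\,a_\eta$ vanish at all levels $j\leqslant\deg\eta$. Together with the mirror argument, this proves (ii).

It also shows that $b^+_\eta[\eta]=\langle o_+,o_-\rangle\,a^+_\eta[\eta]$. By Proposition \ref{prop-corner} and Lemma \ref{lemm-gamma},
\[
\langle o_+,o_-\rangle^{-1}=\omega_{\nu-\eta}(-1)\ \gamma(\nu-\eta,\lambda-\eta)\ t(\lambda-\eta,\nu-\eta)^{1/2}.
\]
Finally, $\gamma(\nu-\eta,\lambda-\eta)=\gamma(\nu,\lambda)\gamma(\lambda,\eta)\gamma(\eta,\nu)\gamma(\eta,\eta)$ and $\gamma(\eta,\eta)=(-1)^{|\eta|}\omega_\eta(-1)$. With (\ref{coord-a}), this gives (iii).\hfill$\square$

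\vskip .2cm
We can now finish the proof of Theorem \ref{theo-R}. The matrix $Z$ is triangular with non-zero diagonal, so the $b_\eta$ form a basis. Let $\eta'\neq\eta$. Computing in the coordinates of sign $+$, we see from Proposition \ref{prop-b} that $\langle\tilde b_{\eta'},b_\eta\rangle$ vanishes unless $\deg\eta'>\deg\eta$. Computing in the coordinates of sign $-$, we see that it vanishes unless $\deg\eta>\deg\eta'$. Hence
\[
\langle\tilde b_{\eta'},b_\eta\rangle=\delta_{\eta',\eta}\ d_\eta\,Z_{\eta\eta}\,b^+_\eta[\eta].
\]
Expand an arbitrary $f$ in the basis $b_\eta$, using $\langle\tilde b_\eta,f\rangle=\sum_\mu d_\mu Z_{\mu\eta}f^+[\mu]$, and take the coordinates of sign $-$. We find
\[
R(\lambda,\nu)_{\mu'\mu}=\sqrt{d_\mu d_{\mu'}}\ \sum_\eta\frac{Z_{\mu'\eta}\,Z_{\mu\eta}}{d_\eta\,Z_{\eta\eta}\,b^+_\eta[\eta]}.
\]
Substitute the values of $Z$ and $b_\eta^+[\eta]$. The factors $n_{\lambda\eta}n_{\nu\eta}$ cancel, and (\ref{theta-mult}) turns the result into (\ref{eq-R}).\hfill$\square$

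\vskip .2cm
If $\lambda$ and $\nu$ consist of columns and have no position in common, then $R(\lambda,\nu)$ is the scalar $\omega_\nu(-1)\gamma(\nu,\lambda)$. In this case (\ref{def-R}) is the classical functional equation for the gamma factor.

\section{Orthogonal form and idempotents of $GL_n(\Fq)$}\label{sec-form}

\subsection{Definitions}

The group $G_n$ is generated by the elements
\[
\bu_k=1+E_{k,k+1},\quad \bl_k=1+E_{k+1,k}\quad(1\leqslant k<n),\qquad \bz_k(a)=\mat{a\,1_k}{0}{0}{1_{n-k}}\quad(1\leqslant k\leqslant n),
\]
where $a\in F^\times$. A {\it pattern} of shape $\lambda$, with $\deg\lambda=n$, is a sequence of multipartitions
\[
\Lambda=(\lambda=\lambda_n\succ\mu_{n-1}\prec\lambda_{n-1}\succ\dots\prec\lambda_1\succ\mu_0\prec\lambda_0),\qquad\deg\lambda_k=k .
\]

Let $\deg\lambda=\deg\nu+1$ and $\mu\in\cI(\lambda,\nu)$. Let $\Phi^\pm_{\lambda\mu\nu}\in\cM(\pi_\nu,\pi_\lambda)$ be the element $f$ with $f^\pm[\mu']=\delta_{\mu',\mu}\sqrt{d_\nu/d_\mu}$. By Lemma \ref{lemm-coord}, for each sign these maps are isometries, and $\pi_\lambda$ is the orthogonal sum of their images. By (\ref{def-R}),
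\begin{equation}\label{Phi-R}
\Phi^+_{\lambda\mu\nu}=\sum_{\mu'}R(\lambda,\nu)_{\mu'\mu}\ \Phi^-_{\lambda\mu'\nu}.
\end{equation}
Thus the vectors
\[
v_\Lambda=\Phi^+_{\lambda_n\mu_{n-1}\lambda_{n-1}}\cdots\ \Phi^+_{\lambda_1\mu_0\lambda_0}(1)
\]
form an orthonormal basis of $\pi_\lambda$. It is adapted to the chain (\ref{chain}): by (F1), the label $\mu_k$ specifies an irreducible module of $P_{k+1}$.

Define operators $\sR_k$, for $0\leqslant k<n$, and $\sS_k$, for $1\leqslant k<n$, by
\begin{align}
\sR_k\,v_\Lambda&=\sum_{\mu}R(\lambda_{k+1},\lambda_k)_{\mu\,\mu_k}\ v_{\Lambda(\mu_k\to\mu)},\label{def-Rk}\\
\sS_k\,v_\Lambda&=q^{k/2}\sum_{\nu}\sqrt{\frac{d_\nu\,d_{\lambda_k}}{d_{\mu_k}d_{\mu_{k-1}}}}\ R(\nu,\lambda_k)_{\mu_{k-1}\,\mu_k}\ v_{\Lambda(\lambda_k\to\nu)}.\label{def-Sk}
\end{align}
Each sum is over all replacements of the indicated label which give a pattern, and the entries of $R$ are given by (\ref{eq-R}). The operators $\sR_k$ are unitary, and $\sR_0=1$.

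\subsection{Formula for the generators}

\begin{theo}\label{theo-main}
Let $n\geqslant1$ and let $\lambda$ be any multipartition of degree $n$. In the orthonormal basis $v_\Lambda$, the irreducible representation $\pi_\lambda$ of $GL_n(\Fq)$ is given by
\begin{equation}\label{eq-main}
\bz_k(a)\,v_\Lambda=\omega_{\lambda_k}(a)\,v_\Lambda,\qquad
\bu_k=\sR_{k-1}^{-1}\,\sS_k\,\sR_{k-1},\qquad
\bl_k=\sR_k^{-1}\,\sS_k^{\top}\,\sR_k .
\end{equation}
\end{theo}
\emph{Proof.} The first formula holds because $\bz_k(a)$ is central in $G_k$. Let $v^{(k)}_\Lambda$ be obtained from $v_\Lambda$ by replacing the factor $\Phi^+_{\lambda_{k+1}\mu_k\lambda_k}$ with $\Phi^-_{\lambda_{k+1}\mu_k\lambda_k}$. These vectors form an orthonormal basis, and $v^{(k)}_\Lambda=\sR_k^{-1}v_\Lambda$ by (\ref{Phi-R}).

\begin{prop}\label{prop-S}
The matrix of $\bu_k$ in the basis $v^{(k-1)}_\Lambda$ is the matrix (\ref{def-Sk}) of $\sS_k$. The matrix of $\bl_k^{-1}$ in the basis $v^{(k)}_\Lambda$ is its complex conjugate.
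\end{prop}
\emph{Proof.} Both elements lie in $G_{k+1}$, so we may assume that $n=k+1$. Fix $\nu$ of degree $k$ and $\mu\in\cI(\lambda,\nu)$.

For a column $\zeta\in F^k$ let $u(\zeta)=\smat{1_k}{\zeta}{0}{1}$, so that $\bu_k=u(e_k)$. The function
\[
f(\zeta)=\Phi^{+*}_{\lambda\mu\nu}\ u(\zeta)\ \Phi^+_{\lambda\mu_k\lambda_k}
\]
belongs to $\cM(\pi_{\lambda_k},\pi_\nu)$, in Case B. The value $\hat f(\xi)$ is obtained by replacing $u(\zeta)$ with $q^{k/2}\Pi_\xi$, where $\Pi_\xi$ is the projector onto the character $u(\zeta)\mapsto\psi(\xi\zeta)$.

For $j<k$, the projector $\epsilon_j^+$ of $G_{k+1}$ is the product of $\Pi_{e_k^\top}$ and the projector $\epsilon_j^+$ of $G_k$. For $j=k$ it is $\Pi_0$. Therefore
\[
f^+_j=q^{k/2}\,\bigl((\Phi^+_{\lambda\mu\nu})_j^+\bigr)^*\,(\Phi^+_{\lambda\mu_k\lambda_k})^+_j .
\]
So $f=0$ unless $\mu=\mu_k$. In that case the only non-zero scalar coordinate of sign $+$ is $f^+[\mu_k]=q^{k/2}\sqrt{d_\nu d_{\lambda_k}}/d_{\mu_k}$. By (\ref{def-R}), for $\mu_{k-1}\prec\nu$,
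\begin{equation}\label{f-minus}
f^-[\mu_{k-1}]=q^{k/2}\sqrt{\frac{d_\nu\,d_{\lambda_k}}{d_{\mu_k}d_{\mu_{k-1}}}}\ R(\nu,\lambda_k)_{\mu_{k-1}\,\mu_k}.
\end{equation}

The operator $f(e_k)$ commutes with $G_{k-1}$, and $w_{k-1,1}f(e_k)=f(e_1)w_{k-1,1}$. Hence, for any $\Phi\in\cM(\pi_{\lambda_{k-1}},\pi_{\lambda_k})$, we have $(f(e_k)\Phi)^-_j=f^-_j\,\Phi^-_j$. In particular,
\[
f(e_k)\ \Phi^-_{\lambda_k\mu_{k-1}\lambda_{k-1}}=f^-[\mu_{k-1}]\ \Phi^-_{\nu\mu_{k-1}\lambda_{k-1}},
\]
the right hand side being zero unless $\mu_{k-1}\prec\nu$. Summing over $\nu$ and using (\ref{f-minus}), we get the first assertion.

For a row $\xi$ let $l(\xi)=\smat{1_k}{0}{\xi}{1}$, so that $\bl_k=l(e_k^\top)$. Define a new element $f\in\cM(\pi_{\lambda_k},\pi_\nu)$ by
\[
\hat f(\xi)=\Phi^{-*}_{\lambda\mu\nu}\ l(-\xi)\ \Phi^-_{\lambda\mu_k\lambda_k}.
\]
The value $f(\zeta)$ is obtained by replacing $l(-\xi)$ with $q^{k/2}$ times the projector onto the character $l(\xi)\mapsto\psi(\xi\zeta)$. Since $w_{k,1}\,l(\xi)\,w_{k,1}^{-1}=\smat{1}{\xi}{0}{1_k}$, the argument above applies with the signs exchanged.

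Thus $f=0$ unless $\mu=\mu_k$, and then the only non-zero scalar coordinate of sign $-$ is $f^-[\mu_k]=q^{k/2}\sqrt{d_\nu d_{\lambda_k}}/d_{\mu_k}$. The matrix $R(\nu,\lambda_k)$ is unitary and symmetric, so its inverse is its complex conjugate. Hence $f^+[\mu_{k-1}]$ is the conjugate of the right hand side of (\ref{f-minus}). Finally,
\[
\hat f(e_k^\top)\ \Phi^+_{\lambda_k\mu_{k-1}\lambda_{k-1}}=f^+[\mu_{k-1}]\ \Phi^+_{\nu\mu_{k-1}\lambda_{k-1}},
\]
which gives the second assertion.\hfill$\square$

\vskip .2cm
By Proposition \ref{prop-S}, $\sS_k$ is unitary, so the inverse of its complex conjugate is $\sS_k^\top$. The formulas (\ref{eq-main}) now follow from $v_\Lambda^{(k)}=\sR_k^{-1}v_\Lambda$.\hfill$\square$

\vskip .2cm
By the Bruhat decomposition, any $g\in G_n$ is a product of $O(n^2)$ of our generators. So (\ref{eq-main}) gives all the matrix coefficients $\pi_\lambda(g)_{\Lambda\Lambda'}$, and the Schur relations yield the following.

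\begin{coro}
For patterns $\Lambda,\Lambda'$ of the same shape $\lambda$ of degree $n$, the elements
\[
E_{\Lambda\Lambda'}=q^{-n(n-1)/2}\,d_\lambda\sum_{g\in G_n}\overline{\pi_\lambda(g)_{\Lambda\Lambda'}}\ g
\]
form a complete system of matrix units of $\mathbb{C}GL_n(\Fq)$. The $E_{\Lambda\Lambda}$ form a complete system of pairwise orthogonal primitive idempotents, adapted to the chain (\ref{chain}).
\end{coro}

In general position the sums disappear. Suppose that $\mu_k=\varnothing$, and that $\lambda_{k-1}$, $\lambda_k$ and $\nu$ consist of columns and pairwise have no position in common. Then the coefficient of $v_{\Lambda(\lambda_k\to\nu)}$ in $\bu_kv_\Lambda$ is
\[
q^{k/2}\sqrt{d_\nu\,d_{\lambda_k}}\ \omega_{\lambda_k}(-1)\ \gamma(\lambda_k,\nu)\ \frac{\gamma(\lambda_{k-1},\lambda_k)}{\gamma(\lambda_{k-1},\nu)}.
\]
This has the shape of the Gelfand--Tsetlin formulas for $\mathfrak{gl}_n$, with Gauss sums in place of linear factors.

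\vskip .2cm
As an example, take a cuspidal representation of $GL_3(\mathbb{F}_2)$. Let $\rho$ be the position of degree $2$, and let $(1)$ and $(1,1)$ denote diagrams in the position of degree $1$. There are three patterns. They all have $\mu_2=\varnothing$, and $(\lambda_2,\mu_1)$ is, in this order, $(\rho,\varnothing)$, $((1,1),\varnothing)$ or $((1,1),(1))$. The formulas (\ref{gauss}) and (\ref{eq-R}) give
\[
\sS_1=\begin{pmatrix}-1&0&0\\0&-1&0\\0&0&1\end{pmatrix},\qquad
\sR_1=\frac12\begin{pmatrix}-2&0&0\\0&1&-\sqrt3\\0&-\sqrt3&-1\end{pmatrix},
\]
\[
\sS_2=\frac13\begin{pmatrix}-1&2\sqrt2&0\\2\sqrt2&1&0\\0&0&-3\end{pmatrix},\qquad
\sR_2=\begin{pmatrix}-\bar z&0&0\\0&z&0\\0&0&z\end{pmatrix},\qquad z=\frac{-3\pm\sqrt{-7}}4 .
\]
The two signs correspond to the two cuspidal representations. One checks directly that the four matrices $\bu_k,\bl_k$ in (\ref{eq-main}) are involutions, that $\bu_1$ commutes with $\bl_2$ and $\bu_2$ with $\bl_1$, and that $\bu_1\bu_2$, $\bu_1\bl_1$ and $\bu_2\bl_2$ have orders $4$, $3$ and $3$.

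\begin{thebibliography}{99}

\bibitem{An} S. Andrews, {\it The unipotent modules of $GL_n(\Fq)$ via tableaux}, J. Algebraic Combin. 47 (2018).

\bibitem{Fa} D. K. Faddeev, {\it Complex representations of the general linear group over a finite field}, Zap. Nauchn. Sem. LOMI 46 (1974).

\bibitem{GK} I. M. Gelfand and D. A. Kazhdan, {\it Representations of the group $GL(n,K)$ where $K$ is a local field}, in: Lie groups and their representations, Halsted, 1975.

\bibitem{Ge} S. I. Gelfand, {\it Representations of the full linear group over a finite field}, Mat. Sb. 83 (1970).

\bibitem{Gr} J. A. Green, {\it The characters of the finite general linear groups}, Trans. Amer. Math. Soc. 80 (1955).

\bibitem{HP} A. Helversen-Pasotto, {\it Darstellungen von $GL(3,\Fq)$ und Gau\ss sche Summen}, Math. Ann. 260 (1982).

\bibitem{Ho} P. N. Hoefsmit, {\it Representations of Hecke algebras of finite groups with BN-pairs of classical type}, thesis, University of British Columbia, 1974.

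\bibitem{HL} R. B. Howlett and G. I. Lehrer, {\it Induced cuspidal representations and generalised Hecke rings}, Invent. Math. 58 (1980).

\bibitem{JKLMZ} N. Jing, I. Kashuba, M. Liu, A. Molev and J. Zhang, {\it Fusion procedure for the Hecke--Clifford superalgebra}, arXiv:2611.39520.

\bibitem{JS} A. Joyal and R. Street, {\it The category of representations of the general linear groups over a finite field}, J. Algebra 176 (1995).

\bibitem{Ju} A. Jucys, {\it On the Young operators of the symmetric group}, Lietuvos Fizikos Rinkinys 6 (1966).

\bibitem{LS} W.-C. W. Li and J. Soto-Andrade, {\it Barnes' identities and representations of $GL(2)$. I. Finite field case}, J. Reine Angew. Math. 344 (1983).

\bibitem{Ma} I. G. Macdonald, {\it Symmetric functions and Hall polynomials}, 2nd edition, Oxford University Press, 1995.

\bibitem{Mo} A. Molev, {\it On the fusion procedure for the symmetric group}, Rep. Math. Phys. 61 (2008).

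\bibitem{Ni} C. Nien, {\it A proof of the finite field analogue of Jacquet's conjecture}, Amer. J. Math. 136 (2014).

\bibitem{OP} O. V. Ogievetsky and L. Poulain d'Andecy, {\it Fusion procedure for Coxeter groups of type B and complex reflection groups $G(m,1,n)$}, Proc. Amer. Math. Soc. 142 (2014).

\bibitem{OV} A. Okounkov and A. Vershik, {\it A new approach to representation theory of symmetric groups}, Selecta Math. 2 (1996).

\bibitem{SZ} D. Soudry and E. Zelingher, {\it On gamma factors for representations of finite general linear groups}, Essential Number Theory 2 (2023).

\bibitem{We} H. Wenzl, {\it Hecke algebras of type $A_n$ and subfactors}, Invent. Math. 92 (1988).

\bibitem{YZ} R. Ye and E. Zelingher, {\it Epsilon factors of representations of finite general linear groups}, J. Number Theory 221 (2021).

\bibitem{Ze} A. V. Zelevinsky, {\it Representations of finite classical groups. A Hopf algebra approach}, Lecture Notes in Math. 869, Springer, 1981.

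\bibitem{Zg} E. Zelingher, {\it On values of the Bessel function for generic representations of finite general linear groups}, Adv. Math. 434 (2023).

\end{thebibliography}

\end{document}
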